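\documentclass[letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,dsfont}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Prob}{Prob}

\title[Lower bounds for eigenfunction restrictions]{Lower bounds for restrictions of eigenfunctions to geodesics in compact hyperbolic surfaces}
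\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a geodesic segment in a compact oriented hyperbolic surface. We prove that either $\gamma$ is a mirror, in which case infinitely many eigenfunctions vanish on it, or every normalized eigenfunction of large frequency $\lambda$ satisfies $\|e_\lambda\|_{L^2(\gamma)}\geq c(\log\lambda)^{-3}$. When the surface and the geodesic are defined over the algebraic numbers, we obtain the sharp bound $\|e_\lambda\|_{L^2(\gamma)}\geq c$. No subsequence is removed, and no Hecke symmetry is assumed. The proof combines the control estimate of Dyatlov and Jin \cite{DJ} with a superrigidity argument for partially defined isometries and, for the sharp bound, a flattening theorem of Boutonnet, Ioana, and Salehi Golsefidy \cite{BISG}.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian surface without boundary, and let $\gamma\subset M$ be a curve of finite length. We consider eigenfunctions
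\begin{align*}
 -\Delta_g e_\lambda=\lambda^2e_\lambda,\qquad \|e_\lambda\|_{L^2(M)}=1,
\end{align*}
and ask for their size on $\gamma$. The pointwise Weyl law gives the answer on average. For any orthonormal eigenbasis,
\begin{align}\label{Weyl}
 \frac{1}{\#\{j:\lambda_j\leq\lambda\}}\sum_{\lambda_j\leq\lambda}\|e_{\lambda_j}\|_{L^2(\gamma)}^2\longrightarrow\frac{|\gamma|}{|M|}.
\end{align}
In negative curvature one expects each individual eigenfunction to be of about this size, unless a symmetry interferes. This article proves the lower bound in that prediction for geodesics in hyperbolic surfaces.

We begin with what is known. Burq, G\'erard, and Tzvetkov \cite{BGT}, and Hu \cite{Hu}, proved that $\|e_\lambda\|_{L^2(\gamma)}\lesssim\lambda^{1/4}$, and that $\lambda^{1/6}$ is an upper bound if $\gamma$ has nonvanishing geodesic curvature. On nonpositively curved surfaces these estimates were improved by powers of $\log\lambda$, by Blair and Sogge \cite{BS} for geodesics and by Park \cite{Park} in the curved case. Both improvements hold on the range of the spectral projector $\mathds{1}_{[\lambda,\lambda+(\log\lambda)^{-1}]}(\sqrt{-\Delta_g})$.

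Less is known about lower bounds. On the flat two-torus, Bourgain and Rudnick \cite{BR11,BR12} proved a uniform lower bound for analytic curves of nonvanishing curvature, and found the curves on which infinitely many eigenfunctions vanish. Wu and Xiao \cite{WX} recently studied both questions for integrable systems. For ergodic geodesic flows, the quantum ergodic restriction theorems of Toth and Zelditch \cite{TZ13}, and Dyatlov and Zworski \cite{DZ13}, give a uniform lower bound on asymmetric curves after a subsequence of density zero is discarded. Toth and Zelditch \cite{TZ21} asked for a description of the curves on which some subsequence is exceptionally small.

For the full sequence on a compact hyperbolic surface, Jung \cite{Jung} proved a lower bound $e^{-C\lambda}$ on geodesic circles. Ghosh, Reznikov, and Sarnak \cite{GRS} obtained a uniform lower bound for even Hecke--Maass forms on long segments of the symmetry axis of the modular surface. Using the full support theorem of Dyatlov and Jin \cite{DJ} and its extension to variable curvature, Galkowski and Zelditch \cite{GZ} showed on negatively curved surfaces that
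\begin{align}\label{Cauchy}
 \|e_\lambda\|_{L^2(\gamma)}+\lambda^{-1}\|\partial_\nu e_\lambda\|_{L^2(\gamma)}\geq c,
\end{align}
where $\partial_\nu$ is the normal derivative. This does not bound either term separately, because the waves arriving from the two sides of $\gamma$ can cancel. The preprint \cite{Pre} announces a uniform bound for the first term, and the absence of invariant nodal lines, in negative curvature. Some hypothesis excluding the following example is necessary for such statements, and we do not use that preprint.

Let $M=\Gamma\backslash\HH$ be a compact oriented hyperbolic surface, and let $\gamma$ be a geodesic segment of positive length, which we lift to $\HH$. We write $r$ for the reflection in the complete geodesic containing the lift, and
\begin{align*}
 \Lambda=\langle\Gamma,r\rangle\subset \mathrm{Isom}(\HH)=PGL_2(\RR).
\end{align*}
We call $\gamma$ a \emph{mirror} if $\Lambda$ is discrete. Let $\sgn k=\pm1$ according as $k$ preserves or reverses orientation. For a mirror, the functions satisfying $f\circ k=(\sgn k)f$ for all $k\in\Lambda$ form an infinite-dimensional subspace of $L^2(M)$, which is spanned by eigenfunctions. All of these eigenfunctions vanish on $\gamma$. Similarly, the $\Lambda$-invariant eigenfunctions have vanishing normal derivative on $\gamma$. Our first theorem says that there is no other obstruction.

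\begin{theorem}\label{ThmA}
Let $M$ be a compact oriented hyperbolic surface, and let $\gamma\subset M$ be a geodesic segment which is not a mirror. Then there are $c>0$ and $\lambda_0$ such that
\begin{align*}
 \|e_\lambda\|_{L^2(\gamma)}\geq\frac{c}{(\log\lambda)^3}\quad\text{and}\quad \lambda^{-1}\|\partial_\nu e_\lambda\|_{L^2(\gamma)}\geq\frac{c}{(\log\lambda)^3},\qquad\lambda\geq\lambda_0.
\end{align*}
The same bounds hold for every unit vector in the range of $\mathds{1}_{[\lambda,\lambda+c(\log\lambda)^{-3}]}(\sqrt{-\Delta_g})$.
\end{theorem}

We say that $(M,\gamma)$ is \emph{algebraic} if, after a conjugation, all elements of $\Lambda$ are represented by matrices with algebraic entries. Surfaces for which $\Gamma$ has algebraic entries are dense in moduli space and include the arithmetic ones. On such a surface, any geodesic with algebraic endpoints gives an algebraic pair, and in particular any closed geodesic does. For these pairs we remove the logarithm.

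\begin{theorem}\label{ThmB}
In Theorem \ref{ThmA}, suppose in addition that $(M,\gamma)$ is algebraic. Then there are $c>0$ and $\lambda_0$ such that
\begin{align*}
 \|e_\lambda\|_{L^2(\gamma)}\geq c\quad\text{and}\quad \lambda^{-1}\|\partial_\nu e_\lambda\|_{L^2(\gamma)}\geq c,\qquad\lambda\geq\lambda_0.
\end{align*}
The same bounds hold for every unit vector in the range of $\mathds{1}_{[\lambda,\lambda+c(\log\lambda)^{-1}]}(\sqrt{-\Delta_g})$.
\end{theorem}

By \eqref{Weyl}, the first bound in Theorem \ref{ThmB} is sharp up to the constant, and the first bound in Theorem \ref{ThmA} is sharp up to the logarithm. The segment may be arbitrarily short. The proofs also apply to the modular surface.

\begin{corollary}\label{Cor}
Let $e_\lambda$ be the normalized Hecke--Maass cusp forms for $PSL_2(\mathbb{Z})$, and let $\gamma\subset\HH$ be a geodesic segment with $r\notin PGL_2(\mathbb{Z})$. Then $\|e_\lambda\|_{L^2(\gamma)}\geq c(\log\lambda)^{-3}$ for large $\lambda$. If the complete geodesic containing $\gamma$ has its endpoints in $\overline{\mathbb{Q}}\cup\{\infty\}$, then $\|e_\lambda\|_{L^2(\gamma)}\geq c$ for large $\lambda$.
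\end{corollary}

\begin{remark}
\begin{enumerate}
\item All mirrors in a compact $M$ lie on finitely many closed geodesics. Indeed, the areas of hyperbolic orbifolds are bounded below, so the index of $\Gamma$ in a discrete $\Lambda$ is bounded. Thus $r$ normalizes one of finitely many finite index subgroups of $\Gamma$, and each of the corresponding covers of $M$ has a finite isometry group.
\item We have not optimized the exponent $3$, and we do not know how to remove the logarithm without the algebraic hypothesis. That hypothesis is used only in Lemma \ref{LemEscape}. The proofs use that $r$ is an isometry, and they do not cover curves with nonvanishing geodesic curvature.
\end{enumerate}
\end{remark}

\subsection*{Outline of the work}
If an eigenfunction is small on $\gamma$, then it is nearly odd with respect to $r$. This holds only microlocally, along the geodesics that cross $\gamma$. Hence the eigenfunction is nearly invariant under each word in $\Gamma$ and $r$ on some part of phase space, but that part shrinks as the word grows. We set this up in \S\ref{S2}.

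The main step is Proposition \ref{PropDense}, proved in \S\ref{S3}. It says that a set of words which is dense near the identity of $PSL_2(\RR)$ acts on one common open set. If not, an averaging argument produces a $\Lambda$-equivariant boundary map over a suitable local field, and this contradicts the nondiscreteness of $\Lambda$. The argument draws on the proof of Margulis's superrigidity theorem (see \cite{Zim}), and on the work of Carri\`ere and Ghys \cite{CG}, and Breuillard and Gelander \cite{BrG}, on the nonamenability of dense subgroups.

In \S\ref{S4} we use the Solovay--Kitaev commutator method (see \cite{DN}) to build a word of length $O((\log\lambda)^3)$ which moves points by a fraction of a wavelength. No oscillating function is nearly invariant under such a motion, and Theorem \ref{ThmA} follows. In \S\ref{S5} we replace the single word by a random walk, following Bourgain and Gamburd \cite{BG}, Bourgain and Yehudayoff \cite{BY}, and Boutonnet, Ioana, and Salehi Golsefidy \cite{BISG}. The local spectral gap theorem of \cite{BISG} does not apply directly, since it may use group elements which do not act on our open set. We therefore construct the walk by hand and quote only their flattening estimate. Corollary \ref{Cor} is proved in \S\ref{S6}.

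\subsection*{Notation}
\begin{enumerate}
\item We write $h=\lambda^{-1}$. The notation $A\lesssim B$ means $A\leq CB$, where $C$ does not depend on $\lambda$ or on the function being estimated.
\item $G=PSL_2(\RR)$, and $\fg$ is its Lie algebra. From now on $g$ denotes an element of $G$.
\item $d$ is the Sasaki distance on $S^*\HH$, which is invariant under $\mathrm{Isom}(\HH)$, and $B(\rho,\delta)$ is an open ball for $d$. The geodesic flow is $\phi_t$.
\item $\Psi_h$ denotes the compactly supported, compactly microlocalized semiclassical pseudodifferential operators on $\HH$. For these, and for $\WF_h$, we follow \cite[Appendix E]{DZ19}. Norms of functions without subscripts are $L^2$ norms.
\end{enumerate}

\section{Some Tools and Reductions for Theorems \ref{ThmA} and \ref{ThmB}}\label{S2}

In \S\S\ref{S2}--\ref{S5}, $\Gamma$ may be any lattice in $G$ such that $\Lambda=\langle\Gamma,r\rangle$ is not discrete. Compactness of $M$ will be needed only to apply \eqref{DJ} below.

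Let $\lambda\gg1$ and $0\leq\eta\leq1$. Throughout, $f$ is a finite linear combination of $L^2$ eigenfunctions with frequencies in $[\lambda,\lambda+\eta]$, with $\|f\|_{L^2(M)}=1$. We lift $f$ to $\HH$ and set
\begin{align*}
 \EE=\|f\|_{L^2(\gamma)}+\eta+h,\qquad w_k=(\sgn k)\,f\circ k-f,\quad k\in\Lambda.
\end{align*}
For the normal derivative, we replace $\|f\|_{L^2(\gamma)}$ by $h\|\partial_\nu f\|_{L^2(\gamma)}$, and $\sgn k$ by $1$. The proof changes only at one place, which we will point out. With $P=-h^2\Delta-1$, we have $\|Pf\|_{L^2(M)}\leq3h\eta$. Hence, for each fixed $k$ and on each compact set,
\begin{align}\label{Pw}
 \|w_k\|+\|h\nabla w_k\|\lesssim1,\qquad \|Pw_k\|\lesssim h\EE.
\end{align}

The theorem of Dyatlov and Jin \cite[Theorem 2]{DJ} states that if $M$ is a compact hyperbolic surface and $a\in C_0^\infty(T^*M)$ does not vanish identically on $S^*M$, then
\begin{align*}
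 \|u\|\leq C\|\mathrm{Op}_h(a)u\|+Ch^{-1}\log(1/h)\|Pu\|,\qquad u\in H^2(M),\quad 0<h\ll1.
\end{align*}
Thus, if $M$ is compact and $A_0\in\Psi_h$ is elliptic at some point of $S^*\HH$, then
\begin{align}\label{DJ}
 1\lesssim\|A_0f\|+\eta\log\lambda.
\end{align}
We are reduced to showing, for one such $A_0$, that $\|A_0f\|$ is small when $\EE$ is small.

For $k\in\Lambda$, let $\Omega_k$ be the set of $\rho\in S^*\HH$ for which there are a constant $C$ and an operator $B\in\Psi_h$, elliptic at $\rho$, such that
\begin{align*}
 \|Bw_k\|\leq C\EE\qquad\text{for all large }\lambda\text{ and all }\eta\text{ and }f.
\end{align*}
By \eqref{Pw}, a microlocal partition of unity, and the elliptic estimate,
\begin{align}\label{elliptic}
 \|Aw_k\|\lesssim\EE\qquad\text{whenever } A\in\Psi_h\text{ and }\WF_h(A)\cap S^*\HH\subset\Omega_k.
\end{align}
This is uniform over bounded families of $A$ whose wave front sets lie in a fixed compact set $K$ with $K\cap S^*\HH\subset\Omega_k$.

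\begin{proposition}\label{PropOmega}
The sets $\Omega_k$ are open and invariant under $\phi_t$. Moreover:
\begin{enumerate}
\item $\Omega_k=S^*\HH$ for $k\in\Gamma$.
\item $\Omega_k\cap k^{-1}\Omega_{k'}\subset\Omega_{k'k}$, and $\Omega_{k^{-1}}=k\Omega_k$.
\item $\Omega_r$ contains every geodesic that crosses the interior of $\gamma$ transversally.
\end{enumerate}
\end{proposition}

We collect the isometries that act on a given ball by setting
\begin{align*}
 \Lambda_\delta(\rho)=\{k\in\Lambda: B(\rho,\delta)\subset\Omega_k\}.
\end{align*}
By Proposition \ref{PropOmega},
\begin{align}\label{groupoid}
 \Gamma\subset\Lambda_\delta(\rho),\qquad\Lambda_\delta(k\rho)=\Lambda_\delta(\rho)k^{-1}\quad\text{for }k\in\Lambda_\delta(\rho).
\end{align}
Also $\Lambda_\delta(\rho)\subset\Lambda_{\delta-\delta'}(\rho')$ if $d(\rho,\rho')\leq\delta'<\delta$. It follows that
\begin{align}\label{products}
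 k_1,\dots,k_N\in\Lambda_\delta(\rho),\quad \max_{i<N}d(k_i\cdots k_1\rho,\rho)\leq\delta'
 \quad\Longrightarrow\quad k_N\cdots k_1\in\Lambda_{\delta-\delta'}(\rho).
\end{align}

\begin{proposition}\label{PropDense}
There are $\rho_*\in S^*\HH$ and $\delta_*>0$ such that the closure of $\Lambda_{\delta_*}(\rho_*)$ contains a neighborhood of the identity in $G$.
\end{proposition}

Both propositions are proved in the next section. We will use the following fact there, and again in \S\ref{S5}.

\begin{lemma}[Lemma 2.1 in \cite{BrG}]\label{LemField}
If $I$ is an infinite subset of a finitely generated integral domain $R$, then there is an embedding of $R$ in a local field $\KK$ under which $I$ is unbounded.
\end{lemma}

Since $\Lambda$ is finitely generated, its elements are represented by matrices of determinant $\pm1$ over a finitely generated subring of $\RR$. Thus, for any sequence of distinct $k_j\in\Lambda$, there is a field embedding inducing an injective homomorphism
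\begin{align}\label{iota}
 \iota:\Lambda\to PGL_2(\KK),\qquad\text{with }\iota(k_j)\to\infty\text{ along a subsequence.}
\end{align}

\subsection{Reduction to words near the identity}
Assume the two propositions for now. We put $|g|=d(g\rho_*,\rho_*)$ for $g\in G$, so that $|g^{-1}|=|g|$ and $|gg'|\leq|g|+|g'|$. Fix $\delta>0$ so small that $\Lambda_{5\delta}(\rho_*)\cap G$ is dense in $\{|g|<5\delta\}$, and set
\begin{align*}
 D=\Lambda_{4\delta}(\rho_*)\cap G.
\end{align*}
Fix $A\in\Psi_h$ with principal symbol $1$ near $\rho_*$ and $\WF_h(A)\cap S^*\HH\subset B(\rho_*,\delta)$. We lift $f$ to a function on $G$ with values in $L^2(\HH)$ by
\begin{align*}
 \Phi(g)=A(f\circ g).
\end{align*}
We also fix $A_0\in\Psi_h$, elliptic at $\rho_*$, whose wave front set lies in a sufficiently small neighborhood of $\rho_*$.

Let $S\subset D$ be finite. A \emph{word} of length $L$ in $S$ is a product $k=s_L\cdots s_1$ with $s_i\in S\cup S^{-1}$. Its \emph{excursion} is $\max_i|s_i\cdots s_1|$.

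\begin{lemma}\label{LemWords}
If $k$ is a word in $S$ of length $L$ and excursion at most $\delta$, then
\begin{align*}
 \|\Phi(kg)-\Phi(g)\|\leq C_SL\,\EE,\qquad |g|\leq\delta.
\end{align*}
\end{lemma}

\begin{proof}
For $s\in S$ and $|g|\leq2\delta$, we have $\Phi(sg)-\Phi(g)=A(w_s\circ g)$. The operator $w\mapsto(A(w\circ g))\circ g^{-1}$ has wave front set $g\WF_h(A)$. This meets $S^*\HH$ inside $B(\rho_*,3\delta)$, whose closure lies in $\Omega_s$. By \eqref{elliptic},
\begin{align*}
 \|\Phi(sg)-\Phi(g)\|\leq C_S\EE,\qquad s\in S,\quad|g|\leq2\delta.
\end{align*}
If $|g|\leq\delta$, all of the points $s_i\cdots s_1g$ lie in $\{|\cdot|\leq2\delta\}$. Of any two consecutive ones, one is obtained from the other by an element of $S$. We add the $L$ resulting estimates.
\end{proof}

\section{Proof of Propositions \ref{PropOmega} and \ref{PropDense}}\label{S3}

\subsection{Proof of Proposition \ref{PropOmega}}
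Openness is clear from the definition. If $B$ is elliptic at $\rho$, the propagation estimate \cite[Theorem E.47]{DZ19} gives a $B'$, elliptic at $\phi_t\rho$, such that
\begin{align*}
 \|B'w\|\lesssim\|Bw\|+h^{-1}\|Pw\|_{L^2(K)}+h\|w\|_{L^2(K)}
\end{align*}
for some compact $K\subset\HH$. Invariance under $\phi_t$ then follows from \eqref{Pw}. For (1), we note that $w_k=0$ when $k\in\Gamma$. For (2), we use \eqref{elliptic} and the identities
\begin{align*}
 w_{k'k}=(\sgn k)\,w_{k'}\circ k+w_k,\qquad w_{k^{-1}}=-(\sgn k)\,w_k\circ k^{-1}.
\end{align*}

Part (3) is a standard energy estimate, which we include. In Fermi coordinates, the metric is $\cosh^2x_2\,dx_1^2+dx_2^2$, the segment $\gamma$ lies in $\{x_2=0\}$, and $r(x_1,x_2)=(x_1,-x_2)$. Set $W=(\cosh x_2)^{1/2}w_r$. By \eqref{Pw},
\begin{align}\label{W}
 \big((hD_2)^2+(\cosh x_2)^{-2}(hD_1)^2-1\big)W=O(h\EE)\quad\text{in }L^2_{\mathrm{loc}}.
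\end{align}
On $x_2=0$, the Cauchy data $(W,hD_2W)$ are $(-2f,0)$. In the case of the normal derivative they are $(0,-2hD_2f)$. In both cases they are $O(\EE)$ in $L^2(\gamma)$.

Let $\rho=(x_1^0,0,\xi_1^0,\xi_2^0)\in S^*\HH$ be based at an interior point of $\gamma$, with $\xi_2^0\neq0$. Choose a smooth, real, nonvanishing $q(x_2,\xi_1)$, constant for large $|\xi_1|$, such that
\begin{align*}
 q=(\sgn\xi_2^0)\big(1-\xi_1^2(\cosh x_2)^{-2}\big)^{1/2}\quad\text{near }(0,\xi_1^0).
\end{align*}
Let $Q$ be the Fourier multiplier in $x_1$ with symbol $q+\frac{h}{2i}q^{-1}\partial_{x_2}q$. A direct computation gives
\begin{align*}
 (hD_2-Q)(hD_2+Q)=(hD_2)^2-q(x_2,hD_1)^2+O_{L^2\to L^2}(h^2).
\end{align*}
Let $b(x_1,x_2,\xi_1)$ solve $\partial_{x_2}b=\partial_{\xi_1}q\,\partial_{x_1}b$, where $b|_{x_2=0}$ is a cutoff to a small neighborhood of $(x_1^0,\xi_1^0)$. Then $B=b(x_1,x_2,hD_1)$ commutes with $hD_2-Q$ up to $O(h^2)$. Let $\chi(x_1)$ be supported in the interior of $\gamma$, and equal to $1$ near $\supp b$ for $|x_2|\leq\epsilon_0$, where $\epsilon_0$ is small. By \eqref{Pw} and \eqref{W}, the function $V=B(hD_2+Q)\chi W$ satisfies
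\begin{align*}
 \|(hD_2-Q)V\|_{L^2(|x_2|\leq\epsilon_0)}\lesssim h\EE,\qquad\|V(\cdot,0)\|\lesssim\EE.
\end{align*}
Since $Q-Q^*=O(h)$, Gronwall's inequality gives $\|V(\cdot,x_2)\|\lesssim\EE$ for $|x_2|\leq\epsilon_0$. The principal symbol of $B(hD_2+Q)\chi$ at $\rho$ is $2\xi_2^0\neq0$. Composing on the left with a microlocal cutoff near $\rho$, we conclude that $\rho\in\Omega_r$. Now (3) follows from invariance under $\phi_t$. \qed

\subsection{Proof of Proposition \ref{PropDense}}
We regard $\partial\HH\times\partial\HH$, up to a null set, as the space of oriented geodesics, with its Lebesgue measure class. Equivariance of measurable maps is understood almost everywhere. We first recall a well-known consequence of Mautner's argument.

\begin{lemma}\label{LemMautner}
Suppose $\Gamma$ acts by isometries on a separable metric space $(X,d_X)$. Then any measurable $\Gamma$-equivariant map $\partial\HH\times\partial\HH\to X$ is constant almost everywhere. In particular, $\Gamma$ is ergodic on $\partial\HH\times\partial\HH$.
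\end{lemma}

\begin{proof}
We lift the map to $\Psi:G\to X$, which is right invariant under the diagonal subgroup. The function
\begin{align*}
 N(g)=\int_{\Gamma\backslash G}\min\{1,d_X(\Psi(xg),\Psi(x))\}\,dx
\end{align*}
is subadditive, tends to $0$ as $g\to1$, and is invariant under conjugation by diagonal matrices. Each upper or lower unipotent matrix has such conjugates tending to $1$. Hence $N$ vanishes on these matrices, which generate $G$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{LemAccumulate}
For some $\rho$ and $\delta$, infinitely many elements of $\Lambda_\delta(\rho)$ lie in one compact subset of $\mathrm{Isom}(\HH)$.
\end{lemma}

\begin{proof}
Suppose not. Since $\Lambda$ is not discrete, we can choose distinct $k_j\in\Lambda$ with $k_j\to1$. By \eqref{iota}, we may assume that $\iota(k_j)\to\infty$ in $PGL_2(\KK)$. Let $Y=\mathbb{P}^1(\KK)$. Point stabilizers in $PGL_2(\KK)$ are solvable, and $\Gamma$ is not virtually solvable, so
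\begin{align}\label{nofinite}
 \iota(\Gamma)\text{ preserves no nonempty finite subset of }Y.
\end{align}

\emph{Step 1.} We construct a measurable map $m:\partial\HH\times\partial\HH\to\Prob(Y)$ such that
\begin{align}\label{equivariant}
 m(k\rho)=\iota(k)m(\rho)\qquad\text{for all }k\in\Lambda\text{ and almost every }\rho\in\Omega_k.
\end{align}
Using a fundamental domain, choose a Borel $\Gamma$-equivariant map $m_0:S^*\HH\to\Prob(Y)$. Let $\mathrm{ht}(\rho)$ be the integer part of the distance from $\rho$ to a fixed $\Gamma$-orbit. By \eqref{groupoid}, $\Lambda_\delta(\rho)$ is a nonempty union of cosets $\Gamma k$. By our assumption, only finitely many of these cosets minimize $\mathrm{ht}(k\rho)$. Let $m_\delta(\rho)$ be the average of
\begin{align*}
 \iota(k)^{-1}m_0(k\rho)
\end{align*}
over the minimizing cosets. This is well defined. It is Borel in $\rho$, since the condition $k\in\Lambda_\delta(\rho)$ is closed in $\rho$. By \eqref{groupoid}, $m_\delta(k\rho)=\iota(k)m_\delta(\rho)$ whenever $k\in\Lambda_\delta(\rho)$.

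The measurable maps $S^*\HH\to\Prob(Y)$ form a weak-$*$ compact convex subset of the dual of $L^1(S^*\HH;C(Y))$. Those satisfying \eqref{equivariant} form a closed convex subset. It contains the limit points of $m_\delta$ as $\delta\to0$, so it is nonempty. It is preserved by $\phi_t$, because each $\Omega_k$ is. The Markov--Kakutani theorem gives a $\phi_t$-invariant element, which is the desired $m=m(a,b)$. Note that $m$ is $\Gamma$-equivariant.

\emph{Step 2.} We show that there is a $\Gamma$-equivariant $\beta:\partial\HH\to Y$, all of whose fibers are null sets, such that
\begin{align}\label{support}
 \supp m(a,b)\subset\{\beta(a),\beta(b)\}\qquad\text{almost everywhere.}
\end{align}
The set of triples of distinct points of $Y$ is a copy of $PGL_2(\KK)$. For a finite measure $\nu$ on $Y$, let $\Theta(\nu)$ be the restriction of $\nu^{\otimes3}$ to this set. It vanishes exactly when $\supp\nu$ has at most two points.

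Suppose that $\nu(a,b)$ is $\Gamma$-equivariant. For $\psi\in C_c(PGL_2(\KK))$, the convolution $\Theta(\nu(a,b))*\psi$ is an equivariant map into $L^1(PGL_2(\KK))$, on which left translations are isometries. By Lemma \ref{LemMautner}, applied for a countable dense set of $\psi$, the measure $\Theta(\nu(a,b))$ is almost everywhere constant. We also note that a nonzero finite measure on $PGL_2(\KK)$ has a bounded stabilizer under left translation.

We apply this to $\nu=m$. Since $\Omega_r$ has positive measure, \eqref{equivariant} shows that the constant $\Theta(m)$ is invariant under $\iota(r)$ as well as $\iota(\Gamma)$. As $\iota(\Lambda)$ is unbounded, $\Theta(m)=0$. Thus $\supp m(a,b)$ has at most two points.

It follows that $\iota(\Gamma)$ is unbounded. Otherwise it would preserve a metric on $Y$, and hence the Hausdorff metric on compact subsets of $Y$. Then $\supp m$ would be constant by Lemma \ref{LemMautner}, contrary to \eqref{nofinite}.

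By Furstenberg's lemma \cite[Proposition 4.3.9]{Zim}, there is a measurable $\Gamma$-equivariant map $\beta_0:\partial\HH\to\Prob(Y)$. We now take
\begin{align*}
 \nu(a,b)=m(a,b)+\beta_0(a)+\beta_0(b).
\end{align*}
Since $\iota(\Gamma)$ is unbounded, $\supp\nu(a,b)$ has at most two points. The condition $\supp\beta_0(a)=\supp\beta_0(b)$ holds on a null or a conull set, by ergodicity. The second case is excluded by Fubini's theorem and \eqref{nofinite}. The cardinality of $\supp\beta_0(a)$ is almost everywhere constant, so it must be $1$. Thus $\beta_0(a)$ is the point mass at some $\beta(a)$, and $\beta(a)\neq\beta(b)$ almost everywhere. This gives \eqref{support}, and shows that the fibers of $\beta$ are null.

\emph{Step 3.} We show that $\beta$ is $\Lambda$-equivariant. By \eqref{support} and ergodicity, either $\beta(b)\in\supp m(a,b)$ almost everywhere, or $\beta(a)\in\supp m(a,b)$ almost everywhere. The two cases are symmetric, and we assume the first. By \eqref{equivariant}, for almost every $(a,b)\in\Omega_r$,
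\begin{align*}
 \beta(rb)\in\supp m(ra,rb)=\iota(r)\supp m(a,b)\subset\{\iota(r)\beta(a),\iota(r)\beta(b)\}.
\end{align*}
For fixed $b$, the equality $\beta(rb)=\iota(r)\beta(a)$ holds only for a null set of $a$. On the other hand, unless $b$ is one of the two fixed points of $r$, the geodesic through the midpoint of $\gamma$ which ends at $b$ is transversal to $\gamma$. By Proposition \ref{PropOmega}, the set $\{a:(a,b)\in\Omega_r\}$ is then open and nonempty. Hence $\beta(rb)=\iota(r)\beta(b)$ for almost every $b\in\partial\HH$, as claimed.

Finally, since $k_j\to1$, we have $\iota(k_j)\beta=\beta\circ k_j\to\beta$ in measure, and so almost everywhere along a subsequence. As the fibers of $\beta$ are null, there are three distinct $y\in Y$ for which $\iota(k_j)y\to y$. This forces $\iota(k_j)\to1$, a contradiction.
\end{proof}

We now finish the proof of Proposition \ref{PropDense}. We call $Z\in\fg$ \emph{admissible} at $\rho$ if, for some $\delta>0$, $\exp(tZ)$ lies in the closure of $\Lambda_\delta(\rho)$ for all sufficiently small $|t|$. Let $\fh(\rho)$ be the linear span of the admissible elements.

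We first check that $\fh(\rho)\neq0$ for some $\rho$. By Lemma \ref{LemAccumulate}, there are distinct $k_j\in\Lambda_\delta(\rho)$ converging to an isometry $k_\infty$. Put $\rho_1=k_\infty\rho$. By \eqref{groupoid}, for large $j$,
\begin{align*}
 g_j=k_{j+1}k_j^{-1}\in\Lambda_\delta(k_j\rho)\subset\Lambda_{\delta/2}(\rho_1),
\end{align*}
and the same holds for $g_j^{-1}$. We write $g_j=\exp(t_jZ_j)$, with $0<t_j\to0$ and $Z_j$ of unit length. After passing to a subsequence, $Z_j\to Z$. For small $|t|$, the powers $g_j^{\lfloor t/t_j\rfloor}$ lie in $\Lambda_{\delta/4}(\rho_1)$ by \eqref{products}, and converge to $\exp(tZ)$. Thus $Z$ is admissible at $\rho_1$.

An element admissible at $\rho$ is admissible at all nearby points. Hence, if $\dim\fh(\rho_*)$ is maximal, then $\fh(\rho)$ equals a fixed subspace $\fh\neq0$ for $\rho$ near $\rho_*$. By Proposition \ref{PropOmega} and \eqref{groupoid}, we also have
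\begin{align*}
 \fh(\phi_t\rho)=\fh(\rho),\qquad\fh(\alpha\rho)=\Ad(\alpha)\fh(\rho),\quad\alpha\in\Gamma.
\end{align*}
Let $X_\rho\in\fg$ generate the unit speed translation along the geodesic of $\rho$. If $\rho$ is near $\rho_*$ and projects to a closed geodesic of length $l$, then $\exp(lX_\rho)\in\Gamma$ maps $\rho$ to $\phi_l\rho$. Therefore $\Ad(\exp(lX_\rho))$ preserves $\fh$. This operator has distinct eigenvalues, and the same eigenvectors as $\mathrm{ad}\,X_\rho$, so $[X_\rho,\fh]\subset\fh$. Closed geodesics are dense, and so this holds for all $\rho$ near $\rho_*$. The corresponding $X_\rho$ fill an open subset of a hyperboloid, and hence span $\fg$. Thus $\fh$ is a nonzero ideal, and $\fh=\fg$.

We can therefore choose a basis $Z_1,Z_2,Z_3$ of $\fg$ admissible at $\rho_*$. By \eqref{products}, there is a $\delta_*>0$ such that $\exp(t_1Z_1)\exp(t_2Z_2)\exp(t_3Z_3)$ lies in the closure of $\Lambda_{\delta_*}(\rho_*)$ for all small $t_1,t_2,t_3$. These products fill a neighborhood of the identity. \qed

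\section{Proof of Theorem \ref{ThmA}}\label{S4}

We choose a Euclidean norm on $\fg\cong\mathfrak{so}(2,1)$ in which the bracket is the cross product followed by a reflection. Then $\|[X,Y]\|\leq\|X\|\|Y\|$, and any $Z$ can be written as $[X,Y]$ with $\|X\|=\|Y\|=\|Z\|^{1/2}$. We fix $\theta=1/20$. The following lemma is a form of the Solovay--Kitaev theorem in which we keep track of the excursion.

\begin{lemma}\label{LemSK}
There is a finite set $S\subset D$ with the following property. For each sufficiently small $Z\in\fg\setminus\{0\}$, there is a word $k$ in $S$, of excursion at most $\delta$ and length $O(|\log\|Z\||^3)$, such that
\begin{align}\label{approx}
 \|\log k-Z\|\leq\theta\|Z\|.
\end{align}
\end{lemma}

\begin{proof}
Let $t_0$ be small, and set $t_1=t_0^2$ and $t_{j+1}=t_j^2/\theta$. By the density of $D$, there is a finite $S\subset D$ such that, whenever $t_1\leq\|Z\|\leq t_0$, some $k\in S$ satisfies \eqref{approx}. We show by induction that, whenever $t_j\leq\|Z\|\leq t_0$, \eqref{approx} is satisfied by a word of length at most $8^{j-1}$ and excursion at most $C\sum_{i\leq j}t_i^{1/2}$, where $C$ does not depend on $j$ or $t_0$.

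Assume this for $j$. First let $t_j^2\leq\|Z\|\leq t_j$, and write $Z=[X,Y]$ as above. The inductive hypothesis applies to $X$ and $Y$, and gives words $x$ and $y$. By the Baker--Campbell--Hausdorff formula,
\begin{align}\label{rough}
 \|\log(xyx^{-1}y^{-1})-Z\|\leq(2\theta+\theta^2)\|Z\|+O(\|Z\|^{3/2})\leq4\theta\|Z\|.
\end{align}

Now let $t_{j+1}\leq\|Z\|<t_j$. Let $k_1$ be the commutator given by \eqref{rough}, and set $Z'=Z-\log k_1$. If $\|Z'\|\leq\theta\|Z\|$, we take $k=k_1$. Otherwise $t_j^2\leq\|Z'\|\leq t_j$, and \eqref{rough} applied to $Z'$ gives a second commutator $k_2$. Then $k=k_2k_1$ satisfies
\begin{align*}
 \|\log k-Z\|\leq16\theta^2\|Z\|+O(\|Z\|^2)\leq\theta\|Z\|.
\end{align*}
In both cases $k$ is a product of at most eight words from the previous stage or their inverses, and each of these eight elements satisfies $|\cdot|\lesssim t_j^{1/2}$. The partial products of an inverse word $x^{-1}$ are partial products of $x$ multiplied by $x^{-1}$. Thus the excursion increases by $O(t_j^{1/2})$. Summing these increments, and starting from the excursion $O(t_0)$ of the letters, we complete the induction.

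We have $\sum_it_i^{1/2}=O(t_0)$, so all excursions are at most $\delta$ if $t_0$ is small. Finally, $t_j/\theta=(t_1/\theta)^{2^{j-1}}$. For the first $j$ with $t_j\leq\|Z\|$, we therefore have $8^{j-1}\lesssim|\log\|Z\||^3$.
\end{proof}

For $Z\in\fg$ and $\rho=(x,\xi)\in T^*\HH$, let $\ell_\rho(Z)=\xi(Z_x)$, where $Z_x$ is the value at $x$ of the Killing field of $Z$. Let $Z_0$ be the shortest vector with $\ell_{\rho_*}(Z_0)=1$. Then $|\ell_{\rho_*}(Z)-1|\leq\theta$ whenever $\|Z-Z_0\|\leq\theta\|Z_0\|$. Since $\WF_h(A_0)$ is close to $\rho_*$, we may assume that
\begin{align}\label{phase}
 \tfrac12\leq\ell_\rho(Z)\leq\tfrac32\qquad\text{for all such }Z\text{ and all }\rho\in\WF_h(A_0).
\end{align}

We apply Lemma \ref{LemSK} to $hZ_0$. This gives a word $k=\exp(hZ)$ of length $O((\log\lambda)^3)$, with $\|Z-Z_0\|\leq\theta\|Z_0\|$. By Lemma \ref{LemWords},
\begin{align*}
 \|A(f\circ k-f)\|=\|\Phi(k)-\Phi(1)\|\lesssim(\log\lambda)^3\EE.
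\end{align*}
In coordinates, $\exp(hZ)x=x+hZ_x+O(h^2)$. Hence the operators $u\mapsto A(u\circ\exp(hZ)-u)$ form a bounded family in $\Psi_h$ for bounded $Z$, and their principal symbols near $\rho_*$ are $e^{i\ell_\rho(Z)}-1$. By \eqref{phase}, they are uniformly elliptic on $\WF_h(A_0)$. The elliptic estimate then gives
\begin{align}\label{localA}
 \|A_0f\|\lesssim(\log\lambda)^3\big(\|f\|_{L^2(\gamma)}+\eta+h\big).
\end{align}
When $M$ is compact, we combine this with \eqref{DJ} to obtain
\begin{align*}
 1\lesssim(\log\lambda)^3\big(\|f\|_{L^2(\gamma)}+\eta+h\big).
\end{align*}
If $\eta\leq c(\log\lambda)^{-3}$ with $c$ small, and $\lambda$ is large, the last two terms can be absorbed. The same argument applies to the normal derivative. This completes the proof. \qed

\section{Proof of Theorem \ref{ThmB}}\label{S5}

In this section we assume that $\Lambda$ has algebraic entries. We will prove the following.

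\begin{proposition}\label{PropGap}
For each $\kappa>0$ there are $c>0$ and $\lambda_0$ such that, if $\lambda\geq\lambda_0$ and $\|A_0f\|\geq\kappa$, then $\EE\geq c$.
\end{proposition}

Theorem \ref{ThmB} follows from this. Indeed, if $\eta\log\lambda$ is small enough, then \eqref{DJ} gives $\|A_0f\|\geq\kappa$ for a fixed $\kappa>0$, while $\eta+h\to0$ as $\lambda\to\infty$.

To state the result we need from \cite{BISG}, we measure distances in $G$ by $\|\Ad x-\Ad y\|$, in the Hilbert--Schmidt norm. For this distance, $B_\tau$ is the ball of radius $\tau$ about the identity, and $H^{(\tau)}$ is the $\tau$-neighborhood of a subgroup $H$. We write $P_\tau$ for the $L^1$-normalized indicator function of $B_\tau$.

\begin{lemma}[Corollary 4.2 in \cite{BISG}]\label{LemFlat}
Given $d_1,d_2,\alpha>0$, there are $\epsilon_0,c_0>0$ with the following property. Let $0<\epsilon<\epsilon_0$, and let $\mu$ be a symmetric probability measure supported in $B_\epsilon$. Suppose that, for all sufficiently small $\tau$ and all proper closed connected subgroups $H\subset G$,
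\begin{align}\label{escape}
 \mu^{*2n}(H^{(\tau)})\leq\tau^{d_1},\qquad n=\left\lfloor d_2\frac{\log(1/\tau)}{\log(1/\epsilon)}\right\rfloor.
\end{align}
Then, for all sufficiently small $\tau$,
\begin{align*}
 \|\mu^{*n}*P_\tau\|_{L^2(G)}\leq\tau^{-\alpha}\qquad\text{whenever }n\geq c_0\frac{\log(1/\tau)}{\log(1/\epsilon)}.
\end{align*}
\end{lemma}

\subsection{A random walk made of words with small excursion}
We first find free generators inside $D$, by the ping-pong method of \cite{BrG}.

\begin{lemma}\label{LemFree}
If $O_1,\dots,O_l$ are nonempty open subsets of $\{|g|<\delta\}$, then there are $s_i\in O_i\cap D$ which freely generate a free group.
\end{lemma}

\begin{proof}
Let $D'=\Lambda_{5\delta}(\rho_*)\cap G$, and choose distinct $k_j\in D'$ with $k_j\to1$. Take $\iota$ as in \eqref{iota}, and let $Y=\mathbb{P}^1(\KK)$. By the Cartan decomposition, after passing to a subsequence there are $p,q\in Y$ such that $\iota(k_j)\to p$ uniformly on compact subsets of $Y\setminus\{q\}$.

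Any nonempty open $O\subset\{|g|<\delta\}$ contains arbitrarily many elements of $D'$, any four of which are linearly independent as $2\times2$ matrices. The embedding $\iota$ preserves this independence. For given $y,y'\in Y$, the condition $\iota(x)y=y'$ is a nontrivial linear condition on the matrix $\iota(x)$, so at most three of these elements satisfy it. We can therefore choose successively $x_i\in O_i\cap D'$, and $x_i'\in D'$ so close to the identity that $x_ix_i'\in O_i$, in such a way that the $2l$ points $\iota(x_i)p$ and $\iota(x_i')^{-1}q$ are distinct. We fix pairwise disjoint small neighborhoods of these points.

Set $s_i=x_ik_jx_i'$ with $j$ large. Then $s_i\in O_i$, and $s_i\in D$ by \eqref{products}. Moreover, $\iota(s_i)$ maps the complement of the neighborhood of $\iota(x_i')^{-1}q$ into the neighborhood of $\iota(x_i)p$. The ping-pong lemma finishes the proof.
\end{proof}

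\begin{lemma}\label{LemEscape}
There are a finite set $S\subset D$ and a number $d_1>0$ with the following property. For arbitrarily small $\epsilon>0$, there is a finitely supported symmetric probability measure $\mu$ on $B_\epsilon$ which satisfies \eqref{escape} with $d_2=d_1$, and such that, for each $t\in\supp\mu$, either $t$ or $t^{-1}$ is a word in $S$ of excursion at most $\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}=\{|g|\leq\delta/2\}$. If $g_0\in\mathcal{B}$ and $O$ is a small neighborhood of $g_0^{-1}$, then $Og\subset\mathcal{B}$ for all $g$ near $g_0$. By compactness, we can list open sets $O_1,\dots,O_l\subset\{|g|<\delta\}$, with repetitions, so that for each $g\in\mathcal{B}$ there are at least two indices $i$ with $O_ig\subset\mathcal{B}$. Let $S=\{s_1,\dots,s_l\}$ be given by Lemma \ref{LemFree}.

For each $L$, there are then at least $2^L$ words of length $L$ which use no inverse letters and have excursion at most $\delta/2$. By freeness, they are distinct elements of $\mathcal{B}$. Let $L$ be large, and put $\epsilon=2^{-L/6}$. Since $\dim G=3$, the pigeonhole principle gives $N\gtrsim2^L\epsilon^3=\epsilon^{-3}$ of these words, say $v_1,\dots,v_N$, such that all of the elements $t_i=v_1^{-1}v_i$ and their inverses lie in $B_\epsilon$. Each $t_i$ is a word of length $2L$ and excursion at most $\delta/2+O(\epsilon)\leq\delta$. Let $\mu$ be the law of $t_i^{\pm1}$, with the index and the sign chosen uniformly.

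Haagerup's inequality \cite{Haa} says that a function $\psi$ on a free group, supported on elements of length at most $L'$, acts by convolution on $\ell^2$ with norm at most $C(1+L')^{3/2}\|\psi\|_{\ell^2}$. For $\mu$, this norm is $O(L^{3/2}\epsilon^{3/2})$, which is at most $\epsilon$ for large $L$. Hence
\begin{align}\label{atoms}
 \mu^{*2n}(\{x\})\leq\epsilon^{2n}\qquad\text{for all }x\in G\text{ and }n\geq1.
\end{align}

Now let $H$ be a proper closed connected subgroup, and let $x,y\in H^{(\tau)}\cap\supp\mu^{*2n}$, where $\tau\leq1$. We use the $SL_2$ trace of the commutator $xyx^{-1}y^{-1}$, which is a polynomial in the entries of $\Ad x$ and $\Ad y$. It equals $2$ on $H\times H$, because $H$ is connected and solvable. Since $\|\Ad x\|,\|\Ad y\|\leq C^n$, we obtain
\begin{align*}
 |\tr(xyx^{-1}y^{-1})-2|\leq C^n\tau
\end{align*}
with a larger $C$. On the other hand, the commutator is a word of length at most $16Ln$ in a fixed finite set of matrices with algebraic entries. By Liouville's inequality, the left side is either $0$ or at least $e^{-C_SLn}$. Thus there is a $C_1$, independent of $L$ and $n$, such that
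\begin{align*}
 \tr(xyx^{-1}y^{-1})=2\qquad\text{if }\tau\leq\epsilon^{C_1n}.
\end{align*}
In that case $x$ and $y$ have a common complex eigenvector. They generate a solvable subgroup of a free group, and so they commute. It follows that $H^{(\tau)}\cap\supp\mu^{*2n}$ lies in a cyclic subgroup of $\langle S\rangle$. Such a subgroup has at most $8Ln+1$ elements of length at most $4Ln$. Taking $d_1=d_2=1/C_1$, and $n$ as in \eqref{escape}, we conclude from \eqref{atoms} that
\begin{align*}
 \mu^{*2n}(H^{(\tau)})\leq(8Ln+1)\epsilon^{2n}\leq(8Ln+1)\epsilon^{-2}\tau^{2d_1}\leq\tau^{d_1}
\end{align*}
for all sufficiently small $\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{PropGap}}
Fix $\chi\in C_0^\infty(\{|g|<\delta\})$ with $0\leq\chi\leq1$ and $\chi=1$ near the identity. We set
\begin{align*}
 F=\chi\Phi\in L^2(G;L^2(\HH)),\qquad\varphi(k)=\int_G\langle F(kg),F(g)\rangle\,dg.
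\end{align*}
The function $\varphi$ is supported in $\{|k|\leq2\delta\}$. Since $\|\nabla f\|_{L^2(M)}\lesssim\lambda$, it is Lipschitz with constant $O(\lambda)$.

\begin{lemma}\label{LemCoeff}
We have $\|\varphi\|_{L^2(G)}\lesssim\lambda^{-1/4}$.
\end{lemma}

\begin{proof}
Write $f=\sum_jc_je_{\lambda_j}$ with orthonormal $e_{\lambda_j}$. Let $\omega_{\lambda_j}$ be the spherical function with eigenvalue $\lambda_j^2$. It satisfies $|\omega_{\lambda_j}(s)|\lesssim(1+\lambda s)^{-1/2}$ for bounded $s\geq0$. By the mean value property of eigenfunctions, if $x,y\in\HH$ are at distance $s$, then
\begin{align*}
 \int_{\Gamma\backslash G}f(kx)\overline{f(ky)}\,dk=C\sum_j|c_j|^2\omega_{\lambda_j}(s).
\end{align*}
By Schur's test, for $v$ supported in a fixed compact subset of $\HH$,
\begin{align}\label{Schur}
 \int_{\Gamma\backslash G}|\langle f\circ k,v\rangle|^2\,dk\lesssim\lambda^{-1/2}\|v\|^2.
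\end{align}
The functions $v_g=A^*\Phi(g)$, for $g\in\supp\chi$, have bounded norms and are supported in a fixed compact set, and
\begin{align*}
 \varphi(k)=\int_G\chi(kg)\chi(g)\langle f\circ(kg),v_g\rangle\,dg.
\end{align*}
The lemma follows from Minkowski's inequality, the change of variables $k\mapsto kg^{-1}$, and \eqref{Schur}.
\end{proof}

Suppose that $\|A_0f\|\geq\kappa$. For $g$ in a small neighborhood of the identity, $g\WF_h(A)$ contains $\WF_h(A_0)$ in its elliptic part, uniformly in $g$. The elliptic estimate thus gives $\|A_0f\|\lesssim\|\Phi(g)\|+h$ for these $g$. Hence there is a $\kappa'>0$, depending only on $\kappa$, such that
\begin{align*}
 \|F\|\geq\kappa'\qquad\text{for large }\lambda.
\end{align*}

Let $\epsilon_0$ and $c_0$ be given by Lemma \ref{LemFlat}, with $\alpha=1/16$ and with $d_1=d_2$ from Lemma \ref{LemEscape}. Take $\mu$ from Lemma \ref{LemEscape}, with $\epsilon<\epsilon_0$. If $t\in\supp\mu$ is a word of excursion at most $\delta$, we write
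\begin{align*}
 F(tg)-F(g)=(\chi(tg)-\chi(g))\Phi(tg)+\chi(g)(\Phi(tg)-\Phi(g)).
\end{align*}
By Lemma \ref{LemWords},
\begin{align}\label{almost}
 \|F(t\,\cdot)-F\|\leq C\epsilon+C_\mu\EE,
\end{align}
where $C$ is independent of $\mu$. Left translations are unitary, so \eqref{almost} also holds for $t^{-1}$, and hence on all of $\supp\mu$. We now fix $\epsilon$, and with it $\mu$, so small that
\begin{align}\label{choice}
 C\epsilon\leq\frac{\kappa'}{4},\qquad\frac{2c_0\log4}{\log(1/\epsilon)}\leq\frac1{16}.
\end{align}

We claim that $\EE>\kappa'/(4C_\mu)$ for large $\lambda$. Suppose not. The operator $\mathcal{T}F=\int F(t\,\cdot)\,d\mu(t)$ is self-adjoint, and \eqref{almost} gives $\langle\mathcal{T}F,F\rangle\geq\frac12\|F\|^2$. By the spectral theorem and Jensen's inequality,
\begin{align*}
 \int_G\varphi\,d\mu^{*2n}=\langle\mathcal{T}^{2n}F,F\rangle\geq4^{-n}\|F\|^2,\qquad n\geq1.
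\end{align*}
We take $\tau=\lambda^{-2}$ and $n=\lceil c_0\log(1/\tau)/\log(1/\epsilon)\rceil$. By \eqref{choice}, the right side is at least $\frac14\kappa'^2\lambda^{-1/16}$. On the other hand, Lemmas \ref{LemFlat} and \ref{LemCoeff}, and the Lipschitz bound for $\varphi$, give
\begin{align*}
 \left|\int_G\varphi\,d\mu^{*2n}\right|\leq\|\varphi\|_{L^2(G)}\|\mu^{*2n}*P_\tau\|_{L^2(G)}+O(\lambda\tau)\lesssim\lambda^{-1/4}\lambda^{1/8}+\lambda^{-1}\lesssim\lambda^{-1/8}.
\end{align*}
These two bounds are incompatible for large $\lambda$. This proves Proposition \ref{PropGap}, and completes the proof of Theorem \ref{ThmB}. \qed

\section{Proof of Corollary \ref{Cor}}\label{S6}

Let $\Gamma=PSL_2(\mathbb{Z})$. This group is a maximal discrete subgroup of $G$, and its normalizer in $\mathrm{Isom}(\HH)$ is $PGL_2(\mathbb{Z})$. If $\Lambda$ were discrete, then $\Lambda\cap G=\Gamma$, so $r$ would normalize $\Gamma$. Thus $\Lambda$ is not discrete when $r\notin PGL_2(\mathbb{Z})$. If the endpoints of the geodesic are algebraic, then $r$, and hence $\Lambda$, has algebraic entries.

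The estimate \eqref{localA} and Proposition \ref{PropGap} were proved for arbitrary lattices, and we apply them to $f=e_\lambda$ with $\eta=0$. In place of \eqref{DJ}, we use the theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou}, which says that the microlocal lifts of Hecke--Maass cusp forms converge to the Liouville probability measure. It gives $\|A_0e_\lambda\|\geq\kappa$ for some $\kappa>0$ and all large $\lambda$. The first assertion of the corollary now follows from \eqref{localA}, and the second from Proposition \ref{PropGap}. \qed

\begin{thebibliography}{BISG17}

\bibitem[BS18]{BS} M. D. Blair and C. D. Sogge, \emph{Concerning Toponogov's theorem and logarithmic improvement of estimates of eigenfunctions}, J. Differential Geom. \textbf{109} (2018).

\bibitem[BG08]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. \textbf{171} (2008).

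\bibitem[BR11]{BR11} J. Bourgain and Z. Rudnick, \emph{On the nodal sets of toral eigenfunctions}, Invent. Math. \textbf{185} (2011).

\bibitem[BR12]{BR12} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[BY13]{BY} J. Bourgain and A. Yehudayoff, \emph{Expansion in $SL_2(\mathbb{R})$ and monotone expanders}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[BISG17]{BISG} R. Boutonnet, A. Ioana, and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208} (2017).

\bibitem[BrG07]{BrG} E. Breuillard and T. Gelander, \emph{A topological Tits alternative}, Ann. of Math. (2) \textbf{166} (2007).

\bibitem[BGT07]{BGT} N. Burq, P. G\'erard, and N. Tzvetkov, \emph{Restrictions of the Laplace-Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007).

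\bibitem[CG85]{CG} Y. Carri\`ere and \'E. Ghys, \emph{Relations d'\'equivalence moyennables sur les groupes de Lie}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985).

\bibitem[DN06]{DN} C. M. Dawson and M. A. Nielsen, \emph{The Solovay-Kitaev algorithm}, Quantum Inf. Comput. \textbf{6} (2006).

\bibitem[DJ18]{DJ} S. Dyatlov and L. Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018).

\bibitem[DZ13]{DZ13} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity \textbf{26} (2013).

\bibitem[DZ19]{DZ19} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, Graduate Studies in Mathematics, vol. 200, Amer. Math. Soc., 2019.

\bibitem[GZ21]{GZ} J. Galkowski and S. Zelditch, \emph{Lower bounds for Cauchy data on curves in a negatively curved surface}, Israel J. Math. \textbf{244} (2021).

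\bibitem[GRS13]{GRS} A. Ghosh, A. Reznikov, and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[Haa79]{Haa} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem[Hu09]{Hu} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to submanifolds}, Forum Math. \textbf{21} (2009).

\bibitem[Jun14]{Jung} J. Jung, \emph{Sharp bounds for the intersection of nodal lines with certain curves}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem[Lin06]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. (2) \textbf{163} (2006).

\bibitem[Non24]{Pre} \emph{Nonexistence of invariant nodal line and improved $L^2$ restriction bounds for Neumann data on negatively curved surface}, preprint, arXiv:2403.19188.

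\bibitem[Par23]{Park} C. Park, \emph{Eigenfunction restriction estimates for curves with nonvanishing geodesic curvatures in compact Riemannian surfaces with nonpositive curvature}, Trans. Amer. Math. Soc. \textbf{376} (2023), 5809--5855.

\bibitem[Sou10]{Sou} K. Soundararajan, \emph{Quantum unique ergodicity for $SL_2(\mathbb{Z})\backslash\mathbb{H}$}, Ann. of Math. (2) \textbf{172} (2010).

\bibitem[TZ13]{TZ13} J. A. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[TZ21]{TZ21} J. A. Toth and S. Zelditch, \emph{Nodal intersections and geometric control}, J. Differential Geom. \textbf{117} (2021).

\bibitem[WX26]{WX} X. Wu and X. Xiao, \emph{Uniform restriction lower bounds and nongeodesic common nodal curves in integrable systems}, preprint, arXiv:2610.23836.

\bibitem[Zim84]{Zim} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Monographs in Mathematics, vol. 81, Birkh\"auser, 1984.

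\end{thebibliography}

\end{document}
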